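\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\wt{\widetilde}
\newcommand\eps{\varepsilon}

\begin{document}

\begin{center}
{\bf\Large The Mittag-Leffler theorem for embedded minimal surfaces in dimensions four and five}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
\begin{quote}\small
{\bf Abstract}\ \
Every open Riemann surface admits a complete conformal minimal embedding into $\R^4$, and four is the least dimension with this property. The embedding can be given ends of finite total curvature on any closed discrete set, with planar principal parts prescribed up to rotation. We do not obtain properness in $\R^4$. For $n\ge5$ we prove a Mittag-Leffler theorem, with approximation and interpolation, for proper embeddings of finite total curvature into $\R^n$. In particular, every compact Riemann surface with finitely many punctures has such an embedding into $\R^5$. This settles the five-dimensional case of a question of Alarc\'on and Vrhovnik.

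\noindent{\bf Keywords}\ \ minimal surface, embedding, Mittag-Leffler theorem, finite total curvature, Riemann surface.

\noindent{\bf Mathematics Subject Classification (2020)}\ \ 53A10, 53C42, 32E30.
\end{quote}

\section{Introduction}

An immersion $u=(u_1,\dots,u_n):M\to\R^n$ of an open Riemann surface is conformal and minimal exactly when $\partial u$ is holomorphic and $\sum_j(\partial u_j)^2=0$. A puncture at which $\partial u$ has a pole is the same thing as a complete end of finite total curvature \cite{CO}, and $|u|\to\infty$ there \cite{JM}. Prescribing such ends on a closed discrete set is thus the Mittag-Leffler problem for minimal surfaces. Alarc\'on and L\'opez \cite{AL22} solved it with complete immersions. Alarc\'on and Vrhovnik \cite[Theorem 1.1]{AV} obtained proper immersions and, when $n\ge5$, proper embeddings.

The bound $n\ge5$ goes back to \cite{AFL16} and reflects the method, which removes double points by a generic perturbation. That method gives nothing in $\R^4$, where transverse double points persist. It has also not been available within the class of complete surfaces of finite total curvature. This paper addresses both limitations. By an {\em embedding} we mean an immersion which is a homeomorphism onto its image. We call $u$ {\em full} if the forms $\partial u_j$ are linearly independent over $\C$.

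\subsection{Embedded minimal surfaces with poles in $\R^4$}

The main theorem lowers the embedding dimension to four for all open Riemann surfaces and all polar sets.

\begin{theorem}\label{th:main}
Let $M$ be an open Riemann surface and let $E\subset M$ be a closed discrete subset, possibly empty. For each $p\in E$ let $f_p$ be a germ of a meromorphic function with a pole at $p$. Then there is a complete full conformal minimal embedding $u:M\setminus E\to\R^4$ with the following properties.
\begin{enumerate}[\rm (i)]
\item For each $p\in E$ there is an $\R$-linear isometry $\iota_p$ of $\C$ into $\R^4$ such that $u-\iota_p\circ f_p$ extends harmonically across $p$. In particular, $p$ is an end of finite total curvature.
\item The harmonic map $(u_1,u_2,u_3):M\setminus E\to\R^3$ is already an embedding.
\end{enumerate}
\end{theorem}

A complete embedded minimal disc in $\R^3$ is proper \cite{CM}, hence it is a plane or a helicoid \cite{MR}. So the unit disc has no complete conformal minimal embedding into $\R^3$, and we get the following.

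\begin{corollary}
The least $n$ such that every open Riemann surface admits a complete conformal minimal embedding into $\R^n$ is $n=4$.
\end{corollary}

To our knowledge, conformal minimal embeddings of arbitrary open Riemann surfaces into $\R^4$ were unknown even without completeness. There were holomorphic embeddings into $\C^2$ of special surfaces \cite[Sections 9.10--9.11]{F} and of some complex structure on each topological type \cite{AL13}, and complete nonproper examples obtained by prescribing two coordinates \cite{AFeL}. The closest general result is due to Alarc\'on and L\'opez \cite{AL-harm}: every open Riemann surface has a proper {\em harmonic} embedding into $\R^4$. Those embeddings are not conformal.

Theorem \ref{th:main} falls short of \cite[Theorem 1.1]{AV} in two respects. Its principal parts are planar and prescribed only up to rotation, and its embeddings are not claimed to be proper. The conjecture that every open Riemann surface has a {\em proper} conformal minimal embedding into $\R^4$ (see \cite{AF}) is not settled here; Remark \ref{rem:proper} locates the difficulty. The approximation statement of \cite[Theorem 1.1]{AV} is false for embeddings into $\R^4$, because of transverse double points.

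\subsection{The Mittag-Leffler theorem with finite total curvature}

Suppose that $M$ is a finitely punctured compact Riemann surface and the polar set is finite. Then the embeddings in \cite[Theorem 1.1]{AV} can be made to have finite total curvature at all their ends.

\begin{theorem}\label{th:FTC}
Let $M$ be the complement of a nonempty finite set in a compact Riemann surface. Let $K\subset M$ be a smoothly bounded Runge compact domain, and let $E$ and $\Lambda$ be disjoint finite subsets of $\mathring K$. Assume that $u:K\setminus E\to\R^n$, $n\ge5$, is a complete conformal minimal immersion of finite total curvature which is injective on $\Lambda$. Given $\eps>0$ and $r\in\N$, there is a proper full conformal minimal embedding $\tilde u:M\setminus E\to\R^n$ of finite total curvature such that $\tilde u-u$ is harmonic on $K$, satisfies $|\tilde u-u|<\eps$ there, and vanishes to order $r$ on $E\cup\Lambda$.
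\end{theorem}

For immersions this is \cite[Theorem 1.2]{AL22} (see \cite{AL26} for nonorientable surfaces), and the question of embeddedness is raised in that paper. It is asked in \cite[Section 1.1]{AV} whether every such $M$ has a complete conformal minimal embedding of finite total curvature into $\R^4$ or $\R^5$. Theorem \ref{th:FTC} answers yes for $\R^5$. We leave the case of $\R^4$ open.

The two theorems also sharpen \cite[Corollary 1.4]{AV}. A complete minimal surface has {\em weak finite total curvature} if its total curvature is finite on each closed subdomain conformal to a finitely punctured compact bordered surface.

\begin{corollary}
For an open Riemann surface $M$ the following are equivalent.
\begin{enumerate}[\rm (i)]
\item Every annular end of $M$ is a puncture.
\item $M$ has a proper conformal minimal embedding into $\R^5$ of weak finite total curvature.
\end{enumerate}
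If $M$ has infinite topology, they are also equivalent to the following.
\begin{enumerate}[\rm (iii)]
\item $M$ has a complete conformal minimal embedding into $\R^4$ of weak finite total curvature.
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite[Corollary 1.4]{AV} and its proof, each of (ii) and (iii) implies (i), and (i) implies (ii) in infinite topology. In finite topology use Theorem \ref{th:FTC}. In infinite topology, the cited proof writes a surface satisfying (i) as $M'\setminus E$, where $M'$ is open and $E$ consists of the punctures. Theorem \ref{th:main} then gives (iii).
\end{proof}

\subsection*{Method and organization of the paper}

A L\'opez--Ros deformation \cite{LR} changes two coordinates of a minimal surface and fixes the others. Combined with Runge approximation as in \cite{AFeL}, it prescribes those two coordinates on given discs, but it is uncontrolled in between. If the surface is a graph over the fixed coordinate plane there, no self-intersections arise. The new point is to use many such projections at once. Their kernels are planes that share a common line, so they can be translated to be pairwise disjoint. This is impossible for nonparallel complex lines in $\C^2$. We cover the surface by graphs lying in prisms with disjoint interiors, and show that this structure survives the enlargement of the domain. We also use the exposing of boundary points of Forstneri\v c and Wold \cite{FW} and the labyrinths of Jorge and Xavier \cite{JX}.

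Section \ref{sec:prelim} collects the analytic tools, and Section \ref{sec:tiles} defines the tiled surfaces just described. Section \ref{sec:enlarge} enlarges their domains. Section \ref{sec:complete} treats completeness and finishes the proof of Theorem \ref{th:main}. Theorem \ref{th:FTC} is proved independently in Section \ref{sec:FTC}.

\section{Notation and preliminaries}\label{sec:prelim}

Until Section \ref{sec:FTC} we fix $M$, $E$ and the germs $f_p$. A {\em region} is a compact connected domain in $M$ with piecewise smooth boundary. A {\em minimal surface on} a compact set $S$ is a conformal minimal immersion $u$ into $\R^4$ of a neighbourhood of $S$ with finitely many points of $\mathring S$ removed. These points are the {\em poles}, and $\partial u$ is required to have a pole at each of them. We say that $\tilde u$ {\em approximates} $u$ on $S$ if $\tilde u-u$ extends harmonically across the poles and is $C^1$-small on $S$. Fullness is preserved by close enough approximation.

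Write $w=u_3+iu_4$ and
\[
\omega_1=\partial(u_1+iu_2),\quad \omega_2=\partial(u_1-iu_2),\quad \omega_3=\partial w,\quad \omega_4=\partial\overline w .
\]
Then $dw=\omega_3+\overline{\omega_4}$, and conformality reads
\begin{equation}\label{eq:null}
\omega_1\omega_2+\omega_3\omega_4=0.
\end{equation}
A L\'opez--Ros deformation replaces $(\omega_3,\omega_4)$ by $(g\omega_3,\omega_4/g)$. Suppose that $u$ has no poles on a disc, and that $f$ is a meromorphic function there whose differential has no zeros. Keeping $u_1,u_2$ and setting
\begin{equation}\label{eq:model}
w=f+\overline b,\qquad db=-\omega_1\omega_2/df,
\end{equation}
gives another minimal surface on the disc.

The following lemma is a variant of known results; compare \cite[Sections 3.6--3.7]{AFL} and the multiplicative sprays in \cite{AL22}. We prove the exact form that we need.

\begin{lemma}\label{lem:approx}
Let $L$ be a region.
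\begin{enumerate}[\rm (a)]
\item Let $S\subset\mathring L$ be a deformation retract of $L$ which is a union of finitely many regions, any two of them meeting in a finite set. Let $v$ consist of minimal surfaces on these regions, one of them full, whose values and differentials agree at common points. Then $v$ can be approximated on $S$ by full minimal surfaces on $L$ with no further poles.
\item Let $u$ be a full minimal surface on $L$ and let $\pi$ be the orthogonal projection onto a $2$-plane. Let $S_0\subset\mathring L$ be a region which contains the poles of $u$ and is a deformation retract of $L$. Let $D\subset\mathring L\setminus S_0$ be a finite union of disjoint closed discs. Let $v$ be a minimal surface on $S=S_0\cup D$, full on $S_0$, with $\pi\circ v=\pi\circ u$. Then $v$ can be approximated on $S$ by full minimal surfaces $\tilde u$ on $L$ which have no further poles and satisfy $\pi\circ\tilde u=\pi\circ u$.
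\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), let $T=\{t\in(\C^*)^4:t_1t_2=t_3t_4\}\cong(\C^*)^3$. Form the components $\omega_j(v)$ after a generic complex orthogonal change of coordinates, so that none of them vanishes identically on a piece of $S$, or at a common point. In case (b), assume that $\pi(x)=(x_1,x_2)$ and let $T=\{(1,1,t,1/t):t\in\C^*\}$. In both cases $T$ acts on the solutions of \eqref{eq:null} by multiplication.

By the Weierstrass theorem there is a meromorphic solution $\theta=(\theta_1,\dots,\theta_4)$ of \eqref{eq:null} on $L$ whose components have the same divisors on $S$ as those of $\omega(v)$. We require the divisors off $S$ to be trivial in case (a). In case (b) we require them to be those of $\omega(u)$, and we take $\theta_j=\omega_j(u)$ for $j=1,2$. Indeed, it suffices to choose $\theta_1,\theta_2,\theta_3$ and solve for $\theta_4$. The components of $\theta$ have no common zeros. Moreover $\omega(v)=t\theta$, where $t:S\to T$ is continuous, and holomorphic on $\mathring S$.

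In case (b), join each disc to $S_0$ by an arc missing the zeros of the $\theta_j$, so that the enlarged set $S$ is a deformation retract of $L$. Extend $t$ over each arc so that $\int(t\theta_3+\overline{\theta_4/t})$ is as close as we wish to the difference of the values of $v_3+iv_4$ at its ends. This is possible because $t\theta_3$ can be any function of large modulus along most of the arc, with any mean value, and then the second term is negligible.

A continuous map $S\to\C^*$ has the form $ke^{\varphi}$ with $k$ holomorphic and zero-free on $L$. By Bishop's version of Mergelyan's theorem \cite{B}, we can therefore approximate $t$ on $S$ by a holomorphic map $\tilde t:L\to T$ that agrees with it to high order at the poles.

It remains to correct the real periods of $\tilde t\theta$. Take a homology basis of $S$ that avoids the poles and has Runge union, and in which each curve has a subarc of its own. On that subarc pick a point where the infinitesimal action of $T$ moves the real integrand in all directions of $\R^4$ in case (a), or of $\ker\pi$ in case (b). In case (a) any point with all $\omega_j\ne0$ will do. There the action fills the hyperplane tangent to the null quadric, and the real parts fill $\R^4$ because a null vector is not proportional to a real one. In case (b) we need $|\omega_3|\ne|\omega_4|$. This can be arranged because $\omega_3/\omega_4$ is nonconstant by fullness.

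Approximating bump functions at these points, we obtain holomorphic maps $\chi_1,\dots,\chi_m$ from $L$ to the Lie algebra of $T$ such that the real period map of $e^{\sum s_k\chi_k}t\theta$ is submersive at $s=0$. We take them to vanish to high order at the poles. We may also make them vanish on any other finite set off the curves. If $\tilde t$ is close enough to $t$, the implicit function theorem gives a small $s$ for which $e^{\sum s_k\chi_k}\tilde t\theta$ has no real periods. This form integrates to the required surface.
\end{proof}

The next lemma adapts the exposing technique of \cite{FW} to regions with corners.

\begin{lemma}\label{lem:expose}
Let $K\Subset L\Subset L'$ be regions such that both inclusions are homotopy equivalences and $E\cap bK=\varnothing$. Let $V\subset bK$ be finite and let $K_0\subset\mathring K$ be compact. There is a homeomorphism $\phi$ of $K$ onto a deformation retract $\phi(K)\subset\mathring L'$ of $L'$, conformal in the interior, with the following properties.
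\begin{enumerate}[\rm (i)]
\item $\phi$ is as close as desired to the identity on $K_0$. It is tangent to the identity to any given order on $E\cap K$, and $E\cap\phi(K)=E\cap K$.
\item The points of $\phi(V)$ are joined to $bL'$ by disjoint arcs which miss $L$ and meet $\phi(K)$ only at their initial points.
\end{enumerate}
\end{lemma}

\begin{proof}
Join the points of $V$ to $bL'$ by disjoint arcs that run outside $K\cup E$ and cross $bL$ once. We treat one point $p\in V$ at a time. Choose an annulus that contains the boundary curve through $p$, reaches $bL'$, and misses $K_0$ and $E\cap K$. Realize it as a round annulus in $\C$, and let $G\subset\C$ be the closed Jordan domain bounded by that curve.

Attach to $G$ a finger of width $1/m$ along the arc from $p$, with its tip outside $L$. Call the resulting Jordan domain $G_m$. By Carath\'eodory's kernel theorem and the length--area lemma \cite[Sections 1.4 and 2.2]{P}, normalized conformal maps $G_m\to G$ converge to the identity uniformly on $G$, and they send the finger to sets shrinking to $p$. After composing with automorphisms that tend to the identity, we may assume that the tip goes to $p$. The inverse maps $\phi_m:G\to G_m$ then tend to the identity uniformly away from $p$.

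Cover a neighbourhood of $K$ and the fingers by compact sets $A$ and $B$ with $\overline{A\setminus B}\cap\overline{B\setminus A}=\varnothing$. We take $B$ to be a closed annulus containing the boundary curve and the finger, and $A\cap B$ to be a thin annulus in $\mathring K$. The splitting lemma \cite[Theorem 9.7.1]{F} states that a biholomorphism close to the identity near $A\cap B$ equals $\beta\circ\alpha^{-1}$. Here $\alpha$ and $\beta$ are biholomorphisms close to the identity near $A$ and $B$, respectively, and they can be taken tangent to it to a given order on a finite set off $A\cap B$. Write $\phi_m=\beta\circ\alpha^{-1}$ for large $m$. Define $\phi=\alpha^{-1}$ on $K\cap A$ and $\phi=\beta^{-1}\circ\phi_m$ on $K\cap B$.

The image of $\phi$ is a small ambient deformation of $K$ with the finger attached. The point $p$ goes to the tip, and the other marked points move as little as we wish. Repeating this for all points of $V$ proves the lemma. The arcs in (ii) are slight deformations of the unused ends of the original arcs.
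\end{proof}

\section{Tiled minimal surfaces}\label{sec:tiles}

We identify $\R^3$ with $\R^3\times\{0\}\subset\R^4$. For a unit vector $\ell\in\R^3$, let $\pi_\ell:\R^4\to\R^3\cap\ell^\perp$ be the orthogonal projection. Its kernel is $\R\ell+\R e_4$. A {\em prism with direction} $\ell$ is a set $\pi_\ell^{-1}(P)$, where $P$ is a compact convex polygon with all angles less than $\pi$. Prisms are invariant under translation along $e_4$, so we regard them as subsets of $\R^3$. Likewise, a plane in $\R^3$ also stands for its product with $\R e_4$.

\begin{definition}\label{def:tiled}
A full minimal surface $u$ on a region $K$ is {\em tiled} if $K$ is divided into finitely many closed discs $Z_j$, called {\em tiles}, with pairwise nonparallel directions $\ell_j$, so that the following hold. We write $\pi_j=\pi_{\ell_j}$.
\begin{enumerate}[\rm (T1)]
\item $\pi_j\circ u$ is harmonic near $Z_j$ (also at the poles) and is a local diffeomorphism at each point of $Z_j$. It maps $Z_j$ homeomorphically onto a convex polygon $P_j$. This defines the edges and vertices of $Z_j$ and the prism $\Pi_j=\pi_j^{-1}(P_j)$.
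\item For $j\ne k$ there are two possibilities. Either $\Pi_j\cap\Pi_k=\varnothing$ and $Z_j\cap Z_k=\varnothing$, or $Z_j\cap Z_k$ is an edge of both tiles, called a {\em seam}. In the second case $\Pi_j$ and $\Pi_k$ lie on opposite sides of a plane containing the image of the seam.
\item The seams are pairwise disjoint. The other edges, called {\em free}, make up $bK$. No pole lies on an edge.
\end{enumerate}
We call $u$ {\em adapted} if its set of poles is $E\cap K$ and, for each $p\in E\cap Z_j$, the map $u-(\Re f_p)\ell_j-(\Im f_p)e_4$ is harmonic at $p$.
\end{definition}

The plane of a seam is parallel to the directions of both adjacent tiles. It meets each of the two prisms exactly over the corresponding edge of its polygon.

\begin{lemma}\label{lem:inj}
If $u$ is tiled on $K$, then $X=(u_1,u_2,u_3)$ is an injective immersion away from the poles. Let $p\in\mathring K$ not be a pole, and let $U$ be a small disc around $p$ that is contained in the union of the tiles containing $p$. Then $X(K\setminus U)$ misses a neighbourhood of $X(p)$. This neighbourhood depends only on $u|_U$, on the directions of those tiles, and on the plane of their seam, if there is one.
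\end{lemma}

\begin{proof}
On each tile $X$ is an injective immersion by (T1). If points of two different tiles have the same image, then by (T2) both lie on a common seam, so they coincide.

If $p\in\mathring Z_j$, take the preimage under $\pi_j$ of a small disc around $\pi_j(u(p))$. If $p$ lies on the seam between $Z_j$ and $Z_k$, take the intersection of two such preimages, one for each tile. In either case we get an open set contained in the union of the one or two prisms concerned. No other prism meets it, since the prisms have disjoint interiors. By (T1) its preimage lies in $U$.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $u$ be tiled on $K$, and let $\tilde u$ be a full minimal surface on a neighbourhood of $K$ with no poles near the edges. Assume that each $\pi_j\circ\tilde u$ is harmonic and sufficiently $C^1$-close to $\pi_j\circ u$ on a fixed neighbourhood of $Z_j$. Then $\tilde u$ has a tiling close to the given one, with the same directions and seam planes. The vertices may be displaced slightly, provided the ends of each seam remain in the preimage of its plane. New vertices may be inserted near free edges, provided the polygons remain convex.
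\end{lemma}

\begin{proof}
The map $\pi_j\circ\tilde u$ is a diffeomorphism near $Z_j$. Each seam is a regular level curve of the linear function of $u$ that defines its plane. Replace it by the nearby level curve for $\tilde u$, which is straight in both adjacent projections. Choose the new vertices, join them by segments in each projection, and take preimages. Adjacent prisms are still separated by their seam plane. Disjoint prisms are separated by a slab parallel to both directions, so they remain disjoint.
\end{proof}

This lemma is used after every approximation, usually without mention. Notice that it imposes no condition on $\tilde u|_{Z_j}$ in the directions $\ell_j$ and $e_4$. When we say that a tiled surface is approximated on a compact set $K_0\subset\mathring K$ by tiled surfaces, we also mean the following. The new region contains $K_0$ in its interior, and the old tiles persist with the same directions and seam planes and change little on $K_0$.

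\section{Enlarging the domain of a tiled surface}\label{sec:enlarge}

In this section $u$ is an adapted tiled surface on $K$, and $K_0\subset\mathring K$ is compact. The first proposition is the heart of the proof. It extends $u$ over an arbitrarily large disc attached along a free edge.

\begin{proposition}\label{prop:disc}
Let $B\subset M$ be a smoothly bounded closed disc with $E\cap bB=\varnothing$. Assume that $B\cap bK$ is an arc in the interior of a free edge, and that it cuts $B$ transversely into two discs. Let $Q\subset\mathring B$ be compact. Then $u$ can be approximated on $K_0$ by an adapted tiled surface on a region whose interior contains $Q$. This region is obtained by perturbing the tiles of $K$ slightly and attaching along an arc a disc in $B$ made of two new tiles.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:approx}(a) we may assume that $u$ is defined on a regular neighbourhood $L$ of $K\cup B$. We have no control of $u$ far from $K$. Enlarge $Q$ so that it contains $E\cap B$.

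Let $Z$ be the tile containing the given edge. By Lemma \ref{lem:stable} we can shorten that edge to an edge $I\subset\mathring B$ that contains $Q\cap bK$ in its interior and has no endpoint on a seam. We can also turn $I$ slightly. Choose orthonormal coordinates on $\R^3$ in which $Z$ has direction $e_3$, with $u_1=0$ on $I$ and $u_1\le0$ on $Z$. Since the directions of the tiles are pairwise nonparallel, a generic position of $I$ ensures that
\begin{equation}\label{eq:generic}
\text{no other tile has direction parallel to $e_1$ or to the plane $\{x_1=0\}$.}
\end{equation}
The new tiles $Z'$ and $Z''$ will have directions $e_2$ and $e_1$, respectively.

\smallskip
{\em Step 1: Model coordinates.}
The level curve $u_1=0$ through $I$ cuts off from $B$ a Jordan domain $U$ disjoint from $K$. Let $\tau=\xi+i\eta$ map $U$ conformally onto $\{\xi>0\}$, with $I$ going to $i[-1,1]$. It extends across $I$ by reflection. Near $I$ we have $u_1=\xi\rho(\xi,\eta)$ with $\rho>0$. Put
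\[
\Delta=\{0\le\xi\le\mu,\ |\eta|\le1+\mu\xi\}.
\]
For large $\mu$, the image under $\tau$ of $Q\cap\overline U$ lies in $\Delta$ and meets $b\Delta$ only in the interior of its base. Let $D$ be a closed disc which is a small neighbourhood of $\tau^{-1}(\Delta)$. Fix $\kappa>\max_I|\partial_\eta\rho|/\rho$, and for small $\delta>0$ set
\[
F=\tau-\delta e^{-i\kappa\tau},\qquad f=\Re F=\xi-\delta e^{\kappa\eta}\cos\kappa\xi .
\]
Then $dF\ne0$ on $D$, and $(f,\eta)$ is a diffeomorphism close to $(\xi,\eta)$. Let $Z''$ be the preimage of $\Delta$ under $(f,\eta)$, and let $I'=\{f=0,\ |\eta|\le1\}$ be its base.

To describe the strip between $I$ and $I'$, put $\xi=\delta s$. As $\delta\to0$, the map $\delta^{-1}(u_1,f)$ converges in $C^1$, locally in the variables $(s,\eta)$, to
\begin{equation}\label{eq:limit}
(s,\eta)\longmapsto\big(s\rho(0,\eta),\ s-e^{\kappa\eta}\big).
\end{equation}
On $\{0\le s\le e^{\kappa\eta},\ |\eta|\le1\}$ its Jacobian $-\kappa\rho e^{\kappa\eta}-s\,\partial_\eta\rho$ is negative by the choice of $\kappa$. Each segment $\eta=\mathrm{const}$ goes to the segment from $(0,-e^{\kappa\eta})$ to $(\rho e^{\kappa\eta},0)$, and both endpoints move away from the origin as $\eta$ increases. So \eqref{eq:limit} is a diffeomorphism of this set onto a convex quadrilateral with one edge on each axis.

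Hence, for small $\delta$, there is a disc $Z'$ with opposite edges $I$ and $I'$ which $(u_1,f)$ maps diffeomorphically onto a convex quadrilateral in $\{u_1\ge0,\ f\le0\}$. The set $Z'\cup Z''$ lies in $\mathring D$, and the interior of $K\cup Z'\cup Z''$ contains $Q$. We fix such a $\delta$. All of this persists under $C^1$-small changes of $f$ and $\eta$.

\smallskip
{\em Step 2: Replacing $u_3$.}
Let $S_0$ be a small neighbourhood of $K$ with a thin strip of $Z$ along $I$ removed. Since the ends of $I$ lie on no seam, $S_0$ contains a neighbourhood of every other tile, as well as $K_0$ and the poles. Shrinking $D$, we have $S_0\cap D=\varnothing$.

Let $v=u$ on $S_0$. On $D$ define $v$ by \eqref{eq:model}, using the function $\lambda F+c$ with large constants $\lambda,c>0$. Then $b=O(1/\lambda)$ with its derivative, so $(v_3-c)/\lambda$ is $C^1$-close to $f$ for large $\lambda$. Apply Lemma \ref{lem:approx}(b) with $\pi=\pi_{e_3}$ and call the result $u$ again.

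The projection of $Z$ is unchanged and the other tiles are only perturbed, so $u$ is still tiled on $K$. Redefine $Z'$, $I'$ and $Z''$ with $(u_3-c)/\lambda$ in place of $f$. Then $(u_1,u_3)$ maps $Z'$ diffeomorphically onto a convex quadrilateral. Its prism $\Pi'$ has direction $e_2$ and satisfies
\[
\Pi'\subset\{0\le x_1\le1,\ c-O(\lambda)\le x_3\le c\}.
\]

\smallskip
{\em Step 3: Replacing $u_2$.}
Now let $S_0$ be a small neighbourhood of $K\cup Z'$ with a thin strip of $Z'$ along $I'$ removed. Let $D$ be a small disc neighbourhood of $Z''$ disjoint from $S_0$. Keep $u_1$ and $u_3$, and on $D$ use \eqref{eq:model} with
\[
v_2+iv_4=-i\lambda'\tau+c'+\overline b,
\]
where $\lambda',c'>0$ are large. Then $(v_2-c')/\lambda'$ is $C^1$-close to $\eta$. Let $v=u$ on $S_0$, and apply Lemma \ref{lem:approx}(b) with $\pi=\pi_{e_2}$.

The projection of $Z'$ is unchanged and the tiles of $K$ are only perturbed. After a small change of $Z''$, the map $(u_3,u_2)$ takes it diffeomorphically onto a convex quadrilateral with the edge $I'$ on $\{x_3=c\}$. Its prism $\Pi''$ has direction $e_1$ and satisfies
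\[
\Pi''\subset\{c\le x_3\le c+O(\lambda),\ |x_2-c'|\le O(\lambda')\}.
\]

\smallskip
{\em Step 4: Separating the prisms.}
The constants are chosen in the order $\lambda,c,\lambda',c'$. The plane $\{x_1=0\}$ separates $\Pi'$ from the prism of $Z$, and $\{x_3=c\}$ separates $\Pi'$ from $\Pi''$. By \eqref{eq:generic}, every other old prism meets $\{|x_1|\le1\}$ in a bounded subset of $\R^3$. So it misses $\Pi'$ when $c$ is large.

Consider next any old prism, including that of $Z$. If its direction is orthogonal to $e_3$, then $x_3$ is bounded on it, and it misses $\Pi''$ when $c$ is large. Otherwise it meets the slab $\{c\le x_3\le c+O(\lambda)\}$ in a bounded set, and it misses $\Pi''$ when $c'$ is large. The new directions are not parallel to old ones by \eqref{eq:generic}. Thus $u$ is tiled on $K\cup Z'\cup Z''$.

\smallskip
{\em Step 5: Inserting the poles.}
Since $\delta$ is small, the points of $E$ in the new part lie in $\mathring Z''$. On a small disc around each such point $p$, keep $u_2,u_3$ and put $v_1+iv_4=f_p+\overline b$ as in \eqref{eq:model}. Apply Lemma \ref{lem:approx}(b) with $\pi=\pi_{e_1}$, these discs, and $v=u$ on a small neighbourhood of $K\cup Z'$. The result is tiled and adapted.
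\end{proof}

The second proposition changes the topology.

\begin{proposition}\label{prop:handle}
Let $\gamma\subset M\setminus E$ be an arc meeting $K$ exactly at its two endpoints. Then $u$ can be approximated on $K_0$ by an adapted tiled surface on a region which lies in any given neighbourhood of $K\cup\gamma$ and is isotopic there to a regular neighbourhood of $K\cup\gamma$.
\end{proposition}

\begin{proof}
{\em Step 1: Placing two prisms.}
Moving $\gamma$ slightly and using Lemma \ref{lem:stable}, we assume that its endpoints $p_1,p_2$ are vertices lying on no seam. For $k=1,2$, let $Z_k$ be the tile containing $p_k$; possibly $Z_1=Z_2$. Choose a supporting plane $H_k$ of its prism $\Pi_k$ that touches it only over this vertex. We choose these planes generically, so that they are not parallel to each other and $H_k$ is parallel to no tile direction other than $\ell_k$.

Let $H$ be a generic plane and put $Y_k=H\cap H_k$. The lines $Y_1,Y_2$ are not parallel to each other or to any tile direction. Let $\pi'_k$ be the projection associated with the direction of $Y_k$. By genericity, $\pi'_k\circ u$ is a local diffeomorphism at $p_k$. Every prism other than $\Pi_k$ meets the unit neighbourhood of $H_k$ in a bounded set. Hence, after translating $H$ far enough, each of these prisms is at distance more than $1$ from $Y_k$.

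The planes $H$ and $H_k$ project under $\pi'_k$ to two lines crossing at the point $\pi'_k(Y_k)$. Within distance $1/2$ of this point, choose a segment $\sigma_k$ that joins the two lines through one of the open quadrants. We take the quadrant on the side of $H_k$ opposite to $\Pi_k$, and we take $\sigma_1$ and $\sigma_2$ on opposite sides of $H$.

Translation along $\ell_k$ moves $\pi'_k(u(p_k))$ along the line $\pi'_k(H_k)$. Apply Lemma \ref{lem:approx}(b) with $\pi=\pi_k$, prescribing such a translate of $u$ on a small disc around $p_k$ and keeping $u$ outside a slightly larger disc. Do this for both values of $k$, and adjust the planes and segments slightly. We may then assume that $\pi'_k(u(p_k))$ is the endpoint of $\sigma_k$ on $\pi'_k(H_k)$.

\smallskip
{\em Step 2: A surface along $\gamma$.}
We may take $\gamma$ real analytic, leaving $p_k$ in the direction that $\pi'_k\circ u$ maps along $\sigma_k$. Divide it at a point $p_0$ into two arcs $\gamma_k\ni p_k$. Since $Y_1$ and $Y_2$ are not parallel, there is a point $x_0\in H$ projecting to the other endpoints of both segments.

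Let $\lambda_k$ be a nonzero linear functional on $\R^4$ that vanishes on $\ker\pi'_k$ and on the direction of $\sigma_k$. The functionals $\lambda_1,\lambda_2$ are independent, and their common kernel is transverse to $H$. Choose a real analytic curve $\Gamma:\gamma_k\to\R^4$ such that $\pi'_k\circ\Gamma$ is a diffeomorphism onto $\sigma_k$. We require that $\Gamma$ has the $1$-jet of $u|_\gamma$ at $p_k$, and that the two curves pass through $x_0$ at $p_0$ with the same velocity.

Next choose a real analytic field $\nu$ along each $\gamma_k$ with
\[
\nu\perp\Gamma',\qquad |\nu|=|\Gamma'|,\qquad \lambda_k(\nu)\ne0 .
\]
We require that $\nu$ equals the derivative of $u$ normal to $\gamma$ at $p_k$, and that the two fields agree at $p_0$. This is possible because $\lambda_k(\Gamma')=0$, the condition of a fixed sign for $\lambda_k(\nu)$ is convex, and both signs can be prescribed independently at $p_0$.

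The form $\frac12(\Gamma'-i\nu)\,ds$ extends holomorphically from $\gamma_k$ and defines a minimal surface near it (Bj\"orling's construction). Its composition with $\pi'_k$ is a diffeomorphism near $\gamma_k$. Restrict it to a thin lens $A_k$ around $\gamma_k$, with corners of nonzero angle at the two ends and with $\gamma_k$ bisecting them.

\smallskip
{\em Step 3: Gluing.}
Let $K^+$ be a region slightly larger than $K$ which contains $K\setminus\{p_1,p_2\}$ in its interior and is bounded near $p_k$ by the curve $u^{-1}(H_k)$. The regions $K^+,A_1,A_2$ meet only at $p_1,p_0,p_2$. Lemma \ref{lem:approx}(a) gives a minimal surface $\tilde u$ near their union that approximates all three pieces.

Translate $H_1,H,H_2$ slightly so that they pass through the images of $p_1,p_0,p_2$. Around each of these points there is a small disc on which both relevant projections of $\tilde u$ are diffeomorphisms. As new seams take arcs in the preimages of the three planes, centred at these points and much shorter than the radii of the discs. In $Z_k$, replace the vertex $p_k$ by its seam.

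The approximation is in $C^1$ and the lenses have nonzero angles. Therefore the segment joining the images under $\pi'_k\circ\tilde u$ of the corners of $A_k$ lies, apart from its ends, in the image of $\mathring A_k$. The thin convex quadrilateral spanned by the two seams then lies in the image of $A_k$ together with the small discs. Take its preimage as a new tile. The choices in Step 1 give (T2).
\end{proof}

\section{Completeness and the proof of Theorem \ref{th:main}}\label{sec:complete}

A labyrinth can be placed inside a tile but not across a seam. We therefore first make the seams long. As before, $u$ is an adapted tiled surface on $K$ and $K_0\subset\mathring K$ is compact.

\begin{lemma}\label{lem:seam}
Given $N>0$, we can approximate $u$ on $K_0$ by an adapted tiled surface $\tilde u$, on a region close to $K$, such that $|\tilde u|>N$ at both ends of every seam.
\end{lemma}

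\begin{proof}
It suffices to treat one end $p$ of a seam $Z_1\cap Z_2$, changing $u$ only slightly near the other ends. Choose coordinates with $\ell_1=\pm e_3$ in which the seam plane is $\{x_1=\mathrm{const}\}$. Let $h=\pm(u_1-\mathrm{const})$, so that $h=0$ on the seam and $h\ge0$ on $Z_2$. Up to an affine map, $\pi_2\circ u$ is $(h,y)$, where $y=u_3+\kappa u_2$ for some $\kappa\in\R$.

Let $\zeta=t+ih$ be a holomorphic coordinate centred at $p$. Reversing $e_3$ if necessary, we have $\partial_ty>0$ at $p$. Write $\omega_3=a\,d\zeta$ and $\omega_4=b\,d\zeta$. Moving $p$ slightly along the seam, we assume $a(0)b(0)\ne0$. A L\'opez--Ros multiplier $g$ changes $\partial_ty$ into $\Re(ag+b/g)+\kappa\,\partial_tu_2$. Consider the harmonic function
\[
\psi(g)=\Re\big(a(0)g+b(0)/g\big)+\kappa\,\partial_tu_2(0),\qquad g\in\C^*,
\]
which satisfies $\psi(1)>0$.

By the maximum principle, the component of $\{\psi>\psi(1)/2\}$ containing $1$ reaches $0$ or $\infty$. Reversing $e_4$ exchanges $a$ and $b$, so we may assume that it reaches $\infty$. It then contains a half-plane $\{\Re(a(0)g)>\mathrm{const}\}$. Join this half-plane to $1$ by a thin channel within the component and take a Riemann map. We obtain $c,\lambda>0$ and a holomorphic function $G$ on $\{\Re z>-c\}$ such that
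\[
G(0)=1,\qquad |G|\ge c,\qquad \psi\circ G\ge c,\qquad a(0)G(z)=\lambda z+O(1).
\]

Let $\sigma$ be a meromorphic function near $K$ whose only pole is $p$, with $\sigma=i/\zeta+O(1)$, and which vanishes to high order at the poles of $u$. Fix a small $r>0$. From a neighbourhood of $K$ of width much less than $r$, remove $p$ and the half-disc $\{|\zeta|<r,\ h<0\}$. The remaining set $\Omega$ has the homotopy type of $K$.

Since $\Re(i/\zeta)\ge0$ for $h\ge0$, the function $G(\eps\sigma)$ is defined on $\Omega$ for small $\eps>0$. It equals $1+O(\eps)$ away from $p$. The spray in the proof of Lemma \ref{lem:approx} provides a holomorphic function $\chi=O(\eps)$, vanishing at $p$ and to high order at the poles, such that the multiplier $g=G(\eps\sigma)e^\chi$ creates no real periods. Let $v$ be the resulting minimal surface on $\Omega$, normalized to agree with $u$ at a point of $K_0$. It satisfies $\pi_1\circ v=\pi_1\circ u$, and it tends to $u$ away from $p$ as $\eps\to0$.

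Near $p$ we have $ag=i\lambda\eps/\zeta+O(1)$ and $1/g=O(1)$, uniformly in $\eps$. Integrating,
\begin{equation}\label{eq:log}
v_3=u_3+o(1),\qquad v_4=u_4+\lambda\eps\log|\zeta|+o(1),
\end{equation}
uniformly as $\eps\to0$. Moreover, $\tilde y=v_3+\kappa u_2$ satisfies
\[
\partial_t\tilde y=\psi(G(\eps\sigma))+O(\eps+|\zeta|)>0\qquad\text{for }|\zeta|\le r,\ h\ge0,\ \zeta\neq0,
\]
provided $r$ and $\eps$ are small. Thus $\tilde y$ is strictly monotone along the level curves of $h$ near $Z_2$, and $(h,\tilde y)$ is an injective local diffeomorphism on the part of $\Omega$ near $Z_2$ where $h\ge0$. By \eqref{eq:log}, its image covers a neighbourhood of the old polygon in $\{h\ge0\}$, except for a short closed segment of the line $h=0$. This segment is its cluster set at $p$.

By \eqref{eq:log} there is a point $p'\ne p$ on the seam, close to $p$, with $|v_4(p')|>N$. Replace the vertex $p$ by $p'$ in both polygons. The new polygon of $Z_2$ avoids the cluster segment, so its preimage is compact in $\Omega$. Let $K'$ be the union of the resulting tiles. Apply Lemma \ref{lem:approx}(b) with $\pi=\pi_1$, with $D=\varnothing$, and with $S_0$ a thin neighbourhood of $K'\cap\Omega$. The projection of $Z_1$ is unchanged, and $S_0$ contains a neighbourhood of every other tile. So the result is tiled and has the required properties.
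\end{proof}

\begin{lemma}\label{lem:lab}
Assume that each component of $bK$ meets a seam, and let $N>0$. Then $u$ can be approximated on $K_0$ by an adapted tiled surface $\tilde u$, on a region close to $K$, with the following property. There is a region $K_1\supset K_0$ in the interior of its domain such that every path from $K_0$ to $bK_1$ avoiding the poles either has $\tilde u$-length greater than $N$ or contains a point where $|\tilde u|>N$.
\end{lemma}

\begin{proof}
Enlarge $K_0$ so that it contains the poles. By Lemma \ref{lem:seam} we may assume that $|u|>N$ at the ends of all seams. Choose a closed collar $A\subset\mathring K\setminus K_0$ parallel to $bK$, so close to $bK$ that $|u|>N$ where $A$ meets the seams. Let $K_1$ be the region bounded by the outer boundary of $A$. Identify each component of $A$ with $S^1\times[0,1]$ so that the seams are vertical segments. Take $\rho>0$ so small that the $3\rho$-neighbourhoods of these segments are disjoint and $|u|>N$ on them.

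In each circle $S^1\times\{j/m\}$, $0<j<m$, make two tiny openings beside each seam, one on either side. Place them at distance $\rho$ from the seam for odd $j$, and at distance $2\rho$ for even $j$. What remains of the circles consists of short arcs crossing the seams, on which $|u|>N$, and long arcs, each lying in the interior of one tile.

A path that crosses $A$ and avoids all these arcs has length at least $(m-2)\rho/2$ in the product metric. The maps $\pi_j\circ u$ are local diffeomorphisms on the tiles. Hence, for large $m$, such a path has length greater than $N$ for every surface whose projections on the tiles are close to these maps.

We now treat the tiles $Z_j$ one after another. Let $D$ consist of thin disc neighbourhoods of the long arcs in $Z_j$. Let $S_0$ be a thin neighbourhood of the union of the other tiles, the short arcs, and the region bounded by the inner boundary of $A$. Apply Lemma \ref{lem:approx}(b) with $\pi=\pi_j$, with $v=u$ on $S_0$, and with $v=u+ce_4$ on $D$ for a large $c$. At the end $|\tilde u|>N$ on all the arcs, while the projections on the tiles have changed as little as we wish.
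\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take a full minimal surface on a small disc in $M\setminus E$. Shrinking the disc, we may assume that some $\pi_\ell$ maps it diffeomorphically onto a convex polygon. This gives an adapted surface $u^1$ with a single tile $K^1$. Choose an exhaustion $M_1\Subset M_2\Subset\cdots$ of $M$ by smoothly bounded Runge regions whose boundaries miss $E$, such that $M_1$ is a disc and $M_1\Subset K^1\Subset M_2$.

We construct adapted tiled surfaces $u^j$ on regions $K^j$, where $M_j\Subset K^j\Subset M_{j+1}$ and $M_j$ is a deformation retract of $K^j$. Suppose that $u^j$ is given. Each of the following four operations approximates on an arbitrary compact subset of the interior of the current region, which we denote by $K$.

First, $M_{j+1}$ retracts onto the union of $K^j$ and finitely many disjoint arcs avoiding $E$. By Proposition \ref{prop:handle} we may therefore assume that $K\Subset M_{j+1}$ is a deformation retract of $M_{j+1}$.

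Second, let $L'\Subset M_{j+2}$ be a regular neighbourhood of $M_{j+1}$. Apply Lemma \ref{lem:expose} with $L=M_{j+1}$ and with $V$ the set of all vertices, and precompose the surface with $\phi^{-1}$. The tiles are carried along by $\phi$. The high order of tangency on $E\cap K$ preserves the principal parts. Shrink the polygons slightly, so that the new surface is defined near its region. All vertices are now joined to $bL'$ by disjoint arcs that miss $M_{j+1}$ and run outside $K$.

Third, these arcs cut $L'\setminus K$ into discs, one for each free edge. The part of $M_{j+1}$ in the closure of each disc is compact and avoids the arcs, the vertices and $bL'$. Hence $M_{j+1}\setminus\mathring K$ is covered by compact subsets of the interiors of pairwise disjoint discs $B\subset\mathring L'$ as in Proposition \ref{prop:disc}, one for each free edge. Apply that proposition to each of them in turn, with small enough perturbations. The new region contains $M_{j+1}$ in its interior and retracts onto it. Each of its boundary components meets a seam.

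Fourth, apply Lemma \ref{lem:lab} with $N=j$ and $K_0\supset M_{j+1}$. This gives $u^{j+1}$ and $K^{j+1}$.

At each stage choose a slightly smaller tiled region $\wt K^j\Subset K^j$ whose interior contains $M_j$ and the region from Lemma \ref{lem:lab}. Make all later approximations on a neighbourhood of $\wt K^j$, with rapidly decreasing errors. The sequence $u^j$ converges to a full conformal minimal immersion $u:M\setminus E\to\R^4$, and $u-u^j$ is harmonic and $C^1$-small near $\wt K^j$. In particular, (i) holds.

By Lemma \ref{lem:stable}, $u$ is tiled on a small perturbation of each $\wt K^j$. Near a given point these tilings have the same directions and seam plane for all large $j$. Lemma \ref{lem:inj} then shows that $(u_1,u_2,u_3)$ is an injective immersion with continuous inverse on its image. This proves (ii), and it follows that $u$ is an embedding.

Finally, suppose that a divergent path in $M\setminus E$ has finite length. Then $u$ is bounded along it. Since $|u|\to\infty$ at each point of $E$, the path leaves every compact subset of $M$. For all large $j$ it thus crosses the collar constructed for $u^{j+1}$. If the errors are small enough, either its length or the supremum of $|u|$ along it exceeds $j/2$. This contradiction shows that $u$ is complete.
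\end{proof}

\begin{remark}\label{rem:proper}
Each tile keeps some free edges at every stage. Attaching a disc to such an edge requires an uncontrolled deformation inside the prism of that tile, and this prism stays at bounded distance from the origin. This is why the construction does not give properness.
\end{remark}

\section{Desingularizing minimal surfaces of finite total curvature}\label{sec:FTC}

Theorem \ref{th:FTC} rests on the following general position theorem. The idea is to deform $\partial u$ inside a bundle of isotropic planes. The admissible deformations then form a vector space, so Sard's theorem applies with no compactness argument at the ends. A {\em regular} map on $\Sigma\setminus\{q\}$ is a holomorphic map that is meromorphic at $q$.

\begin{theorem}\label{th:gp}
Let $\Sigma$ be a compact Riemann surface, let $E\subset\Sigma$ be finite, and let $q\in E$. Let $u:\Sigma\setminus E\to\R^n$, $n\ge5$, be a complete full conformal minimal immersion of finite total curvature which is injective on a finite set $\Lambda\subset\Sigma\setminus E$. Let $r\ge2$. Then there is a finite-dimensional space $\mathcal V$ of regular maps $\Sigma\setminus\{q\}\to\C^n$, vanishing to order $r$ on $\Theta=(E\setminus\{q\})\cup\Lambda$, such that for almost every $F\in\mathcal V$ the map $u+\Re F$ is a proper conformal minimal embedding of finite total curvature.
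\end{theorem}

\begin{proof}
The form $\phi=\partial u$ is meromorphic on $\Sigma$. Choose linear coordinates in which the null quadric is $z_1z_2+z_3z_4+\sum_{j\ge5}z_j^2=0$. The form $\psi=(\phi_4,0,-\phi_2,0,\dots,0)$ is null and orthogonal to $\phi$. It is generically independent of $\phi$, because $\phi_2\not\equiv0$. So $\phi$ and $\psi$ span an algebraic subbundle $P\subset\Sigma\times\C^n$ of rank two with isotropic fibres.

Put $R=\Sigma\setminus\{q\}$. Let $\mathcal F$ be the vector space of regular maps $F:R\to\C^n$ that vanish to order $r$ on $\Theta$ and whose differential takes values in $P$. For $F\in\mathcal F$, the form $\partial(u+\Re F)=\phi+\frac12dF$ takes values in $P$, so it is null. We claim that for $p\in R\setminus\Theta$ and $p'\in R\setminus\{p\}$ the linear maps
\begin{equation}\label{eq:ev}
\mathcal F\ni F\mapsto F(p)-F(p')\in\C^n,\qquad
\mathcal F\ni F\mapsto dF(p)\in P_p\otimes T_p^*R
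\end{equation}
are surjective.

Choose a finite graph $\Gamma\subset R$ which is a deformation retract of $R$ and has $\Theta\cup\{p,p'\}$ among its vertices. Let $\gamma_1,\dots,\gamma_l$ be its oriented edges. Let $\mathcal I$ be the ideal of regular functions $g$ on $R$ such that $g\phi$ vanishes to order $r$ on $\Theta\cup\{p\}$. The map
\[
\mathcal I\ni g\longmapsto\Big(\int_{\gamma_k}g\phi\Big)_{k=1}^l\in(\C^n)^l
\]
is surjective. To see this, suppose that $\sum_k\int_{\gamma_k}g\,\xi_k\cdot\phi=0$ for all $g\in\mathcal I$, where $\xi_k\in\C^n$. Fix $0\ne g_0\in\mathcal I$. Regular functions are dense among continuous functions on $\Gamma$ \cite{B,R}. Therefore $g_0\,\xi_k\cdot\phi$ vanishes along $\gamma_k$, and $\xi_k=0$ by fullness.

Now let $\alpha$ be a regular $P$-valued $1$-form on $R$ vanishing to order $r$ on $\Theta$. Assign to the vertices of $\Gamma$ vectors in $\C^n$, with the vector $0$ on $\Theta$. We can choose $g\in\mathcal I$ so that the integral of $\alpha+g\phi$ along each edge is the difference of the vectors at its ends. Then $\alpha+g\phi=dF$ for some $F\in\mathcal F$ taking the assigned values, and $dF(p)=\alpha(p)$. The value at $p$ is arbitrary. So is $\alpha(p)$, since $R$ is affine. This proves the claim.

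For a finite-dimensional subspace $\mathcal V\subset\mathcal F$, consider the pairs $(p,p')$ as above for which one of the maps \eqref{eq:ev} is not surjective on $\mathcal V$. They form a Zariski closed subset of the algebraic variety of all such pairs. By the claim, the intersection of these subsets over all $\mathcal V$ is empty. By the descending chain condition, one of them is empty. We fix the corresponding $\mathcal V$.

The map
\[
(p,p',F)\longmapsto(u+\Re F)(p)-(u+\Re F)(p')\in\R^n
\]
is then a submersion for distinct $p,p'\in\Sigma\setminus E$ that are not both in $\Lambda$. Its zero set is a manifold of dimension $\dim_\R\mathcal V+4-n<\dim_\R\mathcal V$, so its projection to $\mathcal V$ has measure zero. The values on $\Lambda$ are unchanged and distinct. Hence $u+\Re F$ is injective for almost every $F$.

In the same way, the equation $\phi(p)+\frac12dF(p)=0$ with $p\in R\setminus\Theta$ defines a manifold of real dimension $\dim_\R\mathcal V-2$. As $dF=0$ on $\Lambda$, the map $u+\Re F$ is an immersion for almost every $F$. The poles at $E\setminus\{q\}$ are unchanged, and the pole at $q$ can disappear only for $F$ in a proper affine subspace. So for almost every $F$ the surface is complete and of finite total curvature, hence proper \cite{JM}. A proper injective immersion is an embedding.
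\end{proof}

\begin{proof}[Proof of Theorem \ref{th:FTC}]
By \cite[Theorem 3.1]{AL22}, we can approximate $u$ by a full immersion with the same jets to order $r$ on $E\cup\Lambda$. By \cite[Theorem 1.2]{AL22}, this immersion can in turn be approximated on $K$, with the same interpolation, by a complete conformal minimal immersion $M\setminus E\to\R^n$ of finite total curvature. The latter is full if the approximation is close enough. Apply Theorem \ref{th:gp} to it, taking for $q$ one of the punctures of $M$, and choose $F\in\mathcal V$ generic and small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFeL} A.~Alarc\'on, I.~Fern\'andez, and F.~J.~L\'opez, {\em Harmonic mappings and conformal minimal immersions of Riemann surfaces into $\R^N$}, Calc. Var. Partial Differential Equations {\bf 47} (2013), 227--242.

\bibitem{AF} A.~Alarc\'on and F.~Forstneri\v c, {\em New complex analytic methods in the theory of minimal surfaces: a survey}, J. Aust. Math. Soc. {\bf 106} (2019), 287--341.

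\bibitem{AFL16} A.~Alarc\'on, F.~Forstneri\v c, and F.~J.~L\'opez, {\em Embedded minimal surfaces in $\R^n$}, Math. Z. {\bf 283} (2016), 1--24.

\bibitem{AFL} A.~Alarc\'on, F.~Forstneri\v c, and F.~J.~L\'opez, ``Minimal surfaces from a complex analytic viewpoint'', Springer, Cham, 2021.

\bibitem{AL13} A.~Alarc\'on and F.~J.~L\'opez, {\em Proper holomorphic embeddings of Riemann surfaces with arbitrary topology into $\C^2$}, J. Geom. Anal. {\bf 23} (2013), 1794--1805.

\bibitem{AL22} A.~Alarc\'on and F.~J.~L\'opez, {\em Algebraic approximation and the Mittag-Leffler theorem for minimal surfaces}, Anal. PDE {\bf 15} (2022), 859--890.

\bibitem{AL-harm} A.~Alarc\'on and F.~J.~L\'opez, {\em Proper harmonic embeddings of open Riemann surfaces into $\R^4$}, arXiv:2206.03566.

\bibitem{AL26} A.~Alarc\'on and F.~J.~L\'opez, {\em Complete non-orientable minimal surfaces of finite total curvature: Approximation and interpolation}, arXiv:2610.08163.

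\bibitem{AV} A.~Alarc\'on and T.~Vrhovnik, {\em The Mittag-Leffler theorem for proper minimal surfaces and directed meromorphic curves}, arXiv:2411.16268.

\bibitem{B} E.~Bishop, {\em Subalgebras of functions on a Riemann surface}, Pacific J. Math. {\bf 8} (1958), 29--50.

\bibitem{CO} S.~S.~Chern and R.~Osserman, {\em Complete minimal surfaces in euclidean $n$-space}, J. Anal. Math. {\bf 19} (1967), 15--34.

\bibitem{CM} T.~H.~Colding and W.~P.~Minicozzi II, {\em The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. (2) {\bf 167} (2008), 211--243.

\bibitem{F} F.~Forstneri\v c, ``Stein manifolds and holomorphic mappings'', 2nd edition, Springer, Cham, 2017.

\bibitem{FW} F.~Forstneri\v c and E.~F.~Wold, {\em Bordered Riemann surfaces in $\C^2$}, J. Math. Pures Appl. (9) {\bf 91} (2009), 100--114.

\bibitem{JM} L.~P.~Jorge and W.~H.~Meeks III, {\em The topology of complete minimal surfaces of finite total Gaussian curvature}, Topology {\bf 22} (1983), 203--221.

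\bibitem{JX} L.~P.~Jorge and F.~Xavier, {\em A complete minimal surface in $\R^3$ between two parallel planes}, Ann. of Math. (2) {\bf 112} (1980), 203--206.

\bibitem{LR} F.~J.~L\'opez and A.~Ros, {\em On embedded complete minimal surfaces of genus zero}, J. Differential Geom. {\bf 33} (1991), 293--300.

\bibitem{MR} W.~H.~Meeks III and H.~Rosenberg, {\em The uniqueness of the helicoid}, Ann. of Math. (2) {\bf 161} (2005), 727--758.

\bibitem{P} Ch.~Pommerenke, ``Boundary behaviour of conformal maps'', Springer, Berlin, 1992.

\bibitem{R} H.~L.~Royden, {\em Function theory on compact Riemann surfaces}, J. Anal. Math. {\bf 18} (1967), 295--327.

\end{thebibliography}

\end{document}
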